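\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\mincut}{\mbox{min-cut}}

\begin{document}

\title{Computing linear functions over networks chosen for the task}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A receiver wants $l$ linear combinations of $s$ source messages. We ask whether scalar linear coding is a good way to deliver them when the network, as well as the code, may be chosen. For almost every linear function, it can lose a polynomial factor.
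First, suppose that each relay may read at most $M$ sources. We determine the least communication, over all topologies and all codes, to within a factor of two for every linear function. It has order $l+s/M$, whereas scalar linear codes need order $ls/(l+M)$, up to a logarithm in small fields. Polynomial block length suffices to approach the optimum.
Second, we consider a single evaluation of the function by a depth-two circuit with arbitrary gates. Over prime fields whose elements have polynomially many bits, every $n\times n$ matrix has such a circuit with $O(n^{5/3+\epsilon})$ wires. Almost every matrix needs $\Omega(n^2)$ wires if the gates are linear. The gap is unbounded over all prime fields of size at least $n$, and a similar separation holds for static data structures. The analogue for large fields of the linearization conjecture of Jukna and Schnitger is therefore false.
\end{abstract}

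\section{Introduction}

Network computing studies how a receiver can obtain a function of distributed messages without collecting the messages themselves. Appuswamy and Franceschetti \cite{AF} considered linear functions and a single receiver. They asked when a scalar linear code exists, and whether a cut condition with constant slack guarantees one. Later work sharpened the cut-set bound \cite{GYYL} and concentrated on networks with one layer of relays \cite{GSZ,XG}. With several receivers, linear codes are known to be insufficient \cite{DFZ,LS}. Those examples use topologies built to defeat linear codes, and a designer who could rewire them would have no difficulty.

A more basic question is whether a linear function is best computed linearly when the topology is free. This question has been studied in two forms.

In \emph{linearly separable computation} \cite{WSJC}, each relay may read at most $M$ of the $s$ sources. One chooses which sources it reads so as to minimize the communication needed for $l$ linear combinations. For linear schemes that do not split messages, the worst-case optimum over large fields has order $ls/(l+M)$ \cite{NPME}; see \cite{KE} for several receivers. The cut-set bound has order $l+s/M$. The two quantities can be as far apart as $s$ and $\sqrt s$. To our knowledge it was not known which is the true limit.

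In \emph{circuit complexity}, the function is evaluated once, gates are arbitrary, and wires are counted. Jukna and Schnitger \cite{JS1} asked whether nonlinear gates can help to compute a linear operator. The assertion that they essentially cannot is known as the linearization conjecture. Its main test cases are depth-two circuits and static data structures \cite{DGW}. Over $\F_2$, some matrices need about $n^2/\log n$ wires in depth two as soon as either layer is linear \cite{JS2}. We know of no earlier separation in these two models over any field.

We prove the following.
\begin{enumerate}
\item The cut-set bound is the true limit of linearly separable computation, within a factor of two, for every function and every field (Theorem~\ref{Th:fanin}). Polynomial block length and polynomially many relays suffice up to a factor $s^\epsilon$ (Theorem~\ref{Th:poly}).
\item On grid networks, which can have far fewer relays than sources, block codes attain a constant fraction of the min-cut for every maximum distance separable target. Scalar linear codes are polynomially worse (Theorem~\ref{Th:grid}).
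\item Over prime fields of size at least $n$, nonlinear gates save an unbounded factor in depth two for almost every $n\times n$ matrix. When field elements have polynomially many bits, the factor is $n^{1/3-\epsilon}$ (Theorem~\ref{Th:circuit}). For data structures, time and space both improve polynomially (Theorem~\ref{Th:ds}).
\end{enumerate}
The conjecture of \cite{JS1} was posed over $\F_2$, and we do not settle that case. The first two results hold over $\F_2$; the third needs a field that grows with $n$.

Our codes are built from the cancellation scheme of coded caching, due to Maddah-Ali and Niesen \cite{MN}, in the array form of Yan et al.\ \cite{YCTC}. That scheme was applied to linear demands in \cite{WSJTC}. We run it backwards, so that it gathers a function instead of distributing files, and we also apply it recursively. Arrays of polynomial size were first obtained in \cite{STD} from the graphs of \cite{AMS}. We need a nearly optimal tradeoff at polynomial size, and get it from the overlapping sets of Nisan and Wigderson \cite{NW}. Splitting a field element into residues is an idea used by Kedlaya and Umans \cite{KU}. That long blocks can defeat a parameter count has been seen in secret sharing \cite{AA} and in computation broadcast \cite{YJ}.

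The model is given in Section~\ref{Sec:model}. Section~\ref{Sec:tools} contains the lower bounds and the coding tools. Section~\ref{Sec:main} proves the main results, and Section~\ref{Sec:conclusion} lists open problems.

\subsection{Network model and preliminaries}\label{Sec:model}

We write $[n]=\{1,\dots,n\}$ and take logarithms to base two. A \emph{three-layer network} $\N$ has $s$ sources, a finite set of relays and a receiver. Relay $v$ reads a set $\Gamma_v\subseteq[s]$ of sources. The \emph{fan-in} of $\N$ is $\max_v|\Gamma_v|$.

The target function is given by a matrix $T\in\F_q^{l\times s}$. As in \cite{AF}, when there is a single receiver we assume that $T$ has rank $l$ and no zero column. For $U\subseteq[s]$, let $T_U$ be the submatrix with columns in $U$.

\begin{definition}
In a \emph{code of block length $m$}, source $j$ holds a message $x_j=(x_j(1),\dots,x_j(m))\in\F_q^m$. Relay $v$ sends $n_v$ symbols of $\F_q$, which are an arbitrary function of $(x_j)_{j\in\Gamma_v}$. For every choice of messages, the receiver must output
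\[
y_k(a)=\sum_{j=1}^s T_{kj}\,x_j(a),\qquad k\in[l],\ a\in[m].
\]
The \emph{cost} of the code is $\sum_v n_v/m$, and its \emph{rate} is $m/\max_v n_v$.
\end{definition}

The code is a \emph{linear block code} if all its maps are $\F_q$-linear. It is \emph{scalar linear} if the messages are viewed as elements of $\F_{q^m}$, the relays send elements of that field, and all maps are $\F_{q^m}$-linear. These are the codes of \cite{AF}. A scalar linear code of cost $R$ is a factorization $T=DE$ over $\F_{q^m}$ with inner dimension $R$, in which each row of $E$ is supported on some $\Gamma_v$.

Let $R(T,M)$ be the infimum of the cost over all three-layer networks of fan-in at most $M$ and all codes. Let $R_{\rm sc}(T,M)$ be the same infimum over scalar linear codes. Throughout, $1\le M\le s$. Finally, put
\[
\mincut(\N,T)=\min_{\emptyset\ne U\subseteq[s]}\frac{|\{v:\Gamma_v\cap U\neq\emptyset\}|}{\rank(T_U)} .
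\]

For a single evaluation of $T\in\F_q^{k\times n}$ we use two standard models. A \emph{depth-two circuit} has $n$ inputs, middle gates that read inputs, and $k$ output gates that read middle gates. Each gate computes an arbitrary $\F_q$-valued function of what it reads, and we count wires. A \emph{data structure with space $N$ and time $t$} is such a circuit with $N$ middle gates in which each output reads at most $t$ of them. In both models, ``linear'' means that all gates are linear, so that $T=DE$.

\section{Algebraic framework}\label{Sec:tools}

\subsection{A counting test for scalar linear codes}

For $l\times s$ matrices over $\F_q$, let $h=\max\{l,s\}$ and
\[
\nu=\frac{ls\log q}{2\log(6h^5q)} .
\]
If $q\ge h\ge6$, then $\nu\ge ls/14$. For every $q$ and $h\ge2$ we have $\nu=\Omega(ls/\log h)$.

Call $T$ \emph{typical} if, in every factorization $T=DE$ over the algebraic closure of $\F_q$, the matrices $D$ and $E$ together have more than $\nu$ nonzero entries. The next lemma is a standard count.

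\begin{lemma}\label{Lem:typical}
All but a fraction $q^{-ls/2}$ of the matrices in $\F_q^{l\times s}$ are typical.
\end{lemma}

\begin{proof}
Let $r=\lfloor\nu\rfloor\le h^2$. If $r=0$, only the zero matrix is atypical, so assume $r\ge1$. In a factorization with at most $r$ nonzero entries, we may take the inner dimension to be $r$. There are at most $((l+s)r)^r\le(2h^3)^r$ ways to choose $r$ positions that contain the nonzero entries.

Fix these positions. The expressions $(DE)_{kj}-c$, for $k\in[l]$, $j\in[s]$ and $c\in\F_q$, are $lsq$ polynomials of degree at most two in $r$ variables. Over any field, $u$ polynomials of degree at most $d$ in $r$ variables have at most $\binom{ud+r}{r}\le(ud+1)^r$ zero-patterns \cite{RBG}. The zero-pattern determines $DE$ whenever $DE$ has entries in $\F_q$. Hence the number of atypical matrices is at most
\[
\bigl(2h^3(2h^2q+1)\bigr)^r\le(6h^5q)^r\le q^{ls/2}. \qedhere
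\]
\end{proof}

\subsection{Minimum cut condition}

The following is the usual cut-set bound \cite{AF,GYYL}. It holds for nonlinear codes.

\begin{lemma}\label{Lem:cut}
Every code satisfies $\sum_{v:\Gamma_v\cap U\ne\emptyset}n_v\ge m\,\rank(T_U)$ for all $U\subseteq[s]$. In particular, its rate is at most $\mincut(\N,T)$.
\end{lemma}

\begin{proof}
Set the messages outside $U$ to zero. The output then takes $q^{m\rank(T_U)}$ values, and only relays that read $U$ can vary their transmissions.
\end{proof}

\subsection{Cancellation arrays}

\begin{definition}[cf.\ \cite{YCTC}]\label{Def:array}
An \emph{array} has $m$ rows and $K$ columns, and each cell holds either a star or a label. Whenever two distinct cells $(a,j)$ and $(a',j')$ hold the same label, both $(a,j')$ and $(a',j)$ hold stars. We write $S$ for the number of labels used and $Z$ for the largest number of stars in a column.
\end{definition}

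We identify a label with the set of cells that hold it. The label of the cell $(a,j)$ is written $\lambda(a,j)$.

\begin{example}[\cite{MN}]\label{Ex:MN}
Let the rows be the $\tau$-element subsets $a$ of $[K]$. Put a star in $(a,j)$ if $j\in a$, and the label $a\cup\{j\}$ otherwise. Then
\[
\frac Zm=\frac{\tau}{K},\qquad \frac Sm=\frac{K-\tau}{\tau+1}.
\]
Each row has $\tau$ stars, and each label occupies $\tau+1$ cells.
\end{example}

In this example $S/m$ is at most the reciprocal of $Z/m$, but $m$ is exponentially large. The next lemma gives almost the same tradeoff with polynomially many rows.

\begin{lemma}\label{Lem:array}
For all $0<\epsilon<1$ and $A\ge1$ there is an integer $g=g(\epsilon,A)$ with the following property. For every power of two $P\ge2$ and every $K\le P^A$, there is an array with $K$ columns and
\[
m=P^g,\qquad S\le Pm,\qquad Z\le P^{\epsilon-1}m .
\]
\end{lemma}

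\begin{proof}
Let $\eta\in(0,1/2)$ have binary entropy $\epsilon$, and let $g=\lceil2^{(A+1)/\eta}\rceil$. Write $P=2^b$ and $e=\lfloor\eta b\rfloor$.

A word in $[g]^b$ agrees in more than $e$ positions with at most $2^bg^{b-e-1}$ words. Greedy selection therefore gives at least $g^{\eta b}/2^b\ge P^A$ words, any two of which agree in at most $e$ positions. Take $K$ of them, $c_1,\dots,c_K$, and let
\[
C_j=\{(i,c_j(i)):i\in[b]\}\subseteq[b]\times[g].
\]
Then $|C_j|=b$, and $|C_j\cap C_{j'}|\le e$ for $j\ne j'$.

The rows of the array are the $P^g$ binary matrices $a$ of size $b\times g$. Let $a[j]\in\{0,1\}^b$ be the restriction of $a$ to $C_j$. Put a star in $(a,j)$ if $a[j]$ has at most $e$ ones. Otherwise give this cell the label $(z,a[j])$, where $z$ is obtained from $a$ by setting the entries in $C_j$ to zero.

There are at most $mP$ labels. The fraction of stars in each column is $2^{-b}\sum_{i\le e}\binom bi\le P^{\epsilon-1}$.

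Suppose that distinct cells $(a,j)$ and $(a',j')$ have the same label, with first component $z$. A label and a column determine the row, so $j\ne j'$. Now $z$ vanishes on $C_{j'}$, and $a$ agrees with $z$ outside $C_j$. Thus the ones of $a$ in $C_{j'}$ lie in $C_j\cap C_{j'}$, and $(a,j')$ holds a star. By symmetry, so does $(a',j)$.
\end{proof}

We use arrays in two directions. In the first, the columns are the sources.

\begin{lemma}\label{Lem:gather}
Given an array with $s$ columns, every $T\in\F_q^{l\times s}$ is computed by a linear block code of block length $m$ with the following relays.
\begin{enumerate}
\item For each label, one relay reads the sources in whose columns the label occurs, and sends one symbol.
\item For each row, one relay reads the sources that have a star in that row, and sends $l$ symbols.
\end{enumerate}
\end{lemma}

\begin{proof}
The relay of the label $\lambda$ sends $w_\lambda=\sum_{(a,j)\in\lambda}x_j(a)$. Let $L(a)$ be the set of columns that hold a label in row $a$. For each $k\in[l]$, the relay of row $a$ sends
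\begin{equation}\label{Eq:correction}
r_k(a)=\sum_{j\notin L(a)}T_{kj}\,x_j(a)
-\sum_{j\in L(a)}T_{kj}\sum_{\substack{(a',j')\in\lambda(a,j)\\ (a',j')\ne(a,j)}}x_{j'}(a').
\end{equation}
By Definition~\ref{Def:array}, every source $j'$ in the inner sum has a star in row $a$. So do the sources in the first sum. The relay can therefore evaluate \eqref{Eq:correction}. The receiver outputs
\[
r_k(a)+\sum_{j\in L(a)}T_{kj}\,w_{\lambda(a,j)}=y_k(a). \qedhere
\]
\end{proof}

In the second direction, the columns are users, and their demands need not be linear. Fix a finite field $\F$. A \emph{problem with parameters $(\mu,\beta)$} consists of a set of instances and a set of users. Instance $a$ has data $\xi_a\in\F^\mu$. User $u$ wants $f_{a,u}(\xi_a)\in\F^\beta$ for every $a$, where the functions $f_{a,u}$ are fixed and known.

\begin{lemma}\label{Lem:step}
Let the instances and the users be the rows and the columns of an array, and put $w_\lambda=\sum_{(a,u)\in\lambda}f_{a,u}(\xi_a)$ for each label $\lambda$. User $u$ can find all its answers from $(w_\lambda)_\lambda$ and a \emph{correction} in $\F^{m\beta}$. The correction depends only on those $\xi_a$ for which $(a,u)$ holds a star. All maps involved are linear if the $f_{a,u}$ are.
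\end{lemma}

\begin{proof}
If $(a,u)$ holds a star, let the $a$-th part of the correction be the answer $f_{a,u}(\xi_a)$. Otherwise let it be $f_{a,u}(\xi_a)-w_{\lambda(a,u)}$. This is minus the sum of $f_{a',u'}(\xi_{a'})$ over the other cells $(a',u')$ with the same label. For each such cell, $(a',u)$ holds a star.
\end{proof}

Both the string $(w_\lambda)_\lambda$ and the correction can be treated as new demands. This allows a recursion.

\begin{lemma}\label{Lem:recursion}
Fix an array with $K$ columns, and integers $0\le i\le d$. Consider a problem with parameters $(\mu,\beta)$, with $m^d$ instances and with user set $[K]^d$. There are strings $W_{J,v}$, one for each $i$-element set $J\subseteq[d]$ and each $v\in[K]^J$, with the following properties.
\begin{enumerate}
\item Each string is a function of the data and has length at most
\begin{equation}\label{Eq:length}
m^d\max\bigl\{\mu\,(Z/m)^i,\ \beta\,(S/m)^{d-i}\bigr\}.
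\end{equation}
\item User $u$ can find all its answers from the $\binom di$ strings $W_{J,u_J}$.
\end{enumerate}
If the demands are linear, so are the encoding and the decoding.
\end{lemma}

\begin{proof}
If $i=0$, store all the data in the single string. If $i=d$, store the answers of each user in its own string. For $0<i<d$ we use induction on $d$.

Divide the instances into $m^{d-1}$ groups of size $m$, and write a user as $(u_1,u')$ with $u'\in[K]^{d-1}$. For each group and each $u'$, apply Lemma~\ref{Lem:step} to the $K$ users $(\cdot,u')$. This gives new problems whose instances are the groups and whose users are the elements $u'$.

In the first new problem, the data of a group are those of all its members, and $u'$ wants its string $(w_\lambda)_\lambda$. The parameters are $(m\mu,S\beta)$. Solve it with $(d-1,i)$ in place of $(d,i)$. This defines the strings $W_{J,v}$ with $1\notin J$.

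There is one further problem for each $u_1\in[K]$. The data of a group are those of the members starred in column $u_1$, and $u'$ wants the correction of user $(u_1,u')$. The parameters are $(Z\mu,m\beta)$. Solve it with $(d-1,i-1)$ in place of $(d,i)$. This defines the strings $W_{J,v}$ with $1\in J$ and $v_1=u_1$.

The two bounds on the length are
\[
m^{d-1}\max\bigl\{m\mu(Z/m)^i,\ S\beta(S/m)^{d-1-i}\bigr\}
\quad\text{and}\quad
m^{d-1}\max\bigl\{Z\mu(Z/m)^{i-1},\ m\beta(S/m)^{d-i}\bigr\},
\]
and both equal \eqref{Eq:length}. Each user recovers its string $(w_\lambda)_\lambda$ and its correction in every group, and hence its answers.
\end{proof}

\section{Computing linear functions}\label{Sec:main}

We begin with the least communication that is possible under a bound on the fan-in.

\begin{theorem}\label{Th:fanin}
For every finite field, every target matrix $T\in\F_q^{l\times s}$ and every $M$,
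\begin{equation}\label{Eq:main}
\max\Bigl\{l,\frac sM\Bigr\}\ \le\ R(T,M)\ \le\ l+\frac{s-M+1}{M}.
\end{equation}
The upper bound is attained by a linear block code, on a network that does not depend on $T$. If $T$ is typical, then
\[
R_{\rm sc}(T,M)>\frac{\nu}{l+M}.
\]
\end{theorem}

\begin{proof}
Lemma~\ref{Lem:cut} with $U=[s]$ gives $R(T,M)\ge l$. Summing the same lemma over the $s$ singletons gives $M\sum_vn_v\ge sm$.

For the upper bound, apply Lemma~\ref{Lem:gather} to Example~\ref{Ex:MN} with $K=s$ and $\tau=M-1$. The relays of the labels read $M$ sources each, and those of the rows read $M-1$. The cost is $l+S/m=l+(s-M+1)/M$.

A scalar linear code of cost $R$ gives a factorization of $T$ with at most $R(l+M)$ nonzero entries. This proves the last claim.
\end{proof}

For example, let $l=M=\sqrt s$. Every linear function then has cost less than $2\sqrt s$. For a typical function, the best scalar linear code on the best network has cost more than $s/28$ if $q\ge s\ge 6$, and $\Omega(s/\log s)$ over every field.

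\begin{remark}
The bounds in \eqref{Eq:main} agree asymptotically when $lM/s$ tends to zero or to infinity. Between these regimes they can be brought closer if every $l$ columns of $T$ are independent. Averaging Lemma~\ref{Lem:cut} over all sets $U$ of size $l$ gives
\[
R(T,M)\ge\frac{l}{1-\binom{s-M}{l}\big/\binom sl}.
\]
If $l,M=o(s)$ and $lM/s\to x\in(0,\infty)$, the ratio of the upper bound to this one tends to $(1+1/x)(1-e^{-x})<1.3$.
\end{remark}

\begin{remark}
The code can be read as interference alignment. A label relay adds symbols from different sources and different time indices, and it ignores $T$. When the receiver combines these sums to obtain $y_k(a)$, it picks up unwanted terms. The array ensures that all of them come from one small set of sources, whatever the matrix is. A single relay that reads this set can cancel them together.
\end{remark}

The same argument applies when the $l$ outputs go to $l$ different receivers, which is the setting of \cite{KE}.

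\begin{corollary}\label{Cor:multi}
Suppose that receiver $k$ wants $y_k$, that each relay reads at most $M$ sources, and that each relay broadcasts to at most $\Delta\le l$ receivers. If $T$ has rank $l$ and no zero entry, the infimum of the cost lies between
\[
\max\Bigl\{l,\frac{ls}{M\Delta}\Bigr\}
\]
and three times this quantity. For typical $T$, scalar linear codes have cost more than $\nu/(M+\Delta)$.
\end{corollary}

\begin{proof}
The receivers together learn the whole function, so the cost is at least $l$. For each pair $(k,j)$, the relays that read source $j$ and reach receiver $k$ must send at least $m$ symbols. A relay serves at most $M\Delta$ such pairs, so the cost is at least $ls/(M\Delta)$.

Applying Theorem~\ref{Th:fanin} to groups of at most $\Delta$ rows gives cost at most $l+\lceil l/\Delta\rceil s/M\le l+2ls/(M\Delta)$. A scalar linear code of cost $R$ gives a factorization with at most $R(M+\Delta)$ nonzero entries.
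\end{proof}

The network in Theorem~\ref{Th:fanin} is exponentially large. We now show that this is unnecessary.

\begin{theorem}\label{Th:poly}
For every $0<\epsilon<1$ there is a constant $C$ such that the following holds for all $s\ge2$. For every target matrix $T\in\F_q^{l\times s}$ and every $M$, there is a linear block code of fan-in at most $M$ and cost at most
\[
2l+\frac{3s^{1+\epsilon}}{M},
\]
whose block length and number of relays are at most $s^C$.
\end{theorem}

\begin{proof}
Let $P$ be the least power of two with $P\ge s^{1+\epsilon}/M$. Then $s\le P^{1/\epsilon}$. Also $P\ge(s/M)^{1+\epsilon}$, which gives $P^{1-\epsilon/2}\ge s/M$. Take the array of Lemma~\ref{Lem:array} with parameters $(\epsilon/2,1/\epsilon)$ and $K=s$, and apply Lemma~\ref{Lem:gather}.

Some relays may read too many sources. Since the code is linear, a relay that reads $r$ sources can be replaced by $\lceil r/M\rceil$ relays that read at most $M$ each. The receiver adds their transmissions.

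There are at most $sm$ labelled cells, so the label relays become at most $S+sm/M\le(P+s/M)m$ relays. There are at most $sZ$ stars, so the row relays become at most
\[
m+\frac{sZ}{M}\le m\Bigl(1+\frac sMP^{\epsilon/2-1}\Bigr)\le2m
\]
relays. The cost is at most $P+s/M+2l$, and $P\le2s^{1+\epsilon}/M$. Finally, $m=P^g\le(2s^2)^g$, where $g$ depends only on $\epsilon$.
\end{proof}

The block length cannot be subpolynomial in general. Take a linear block code of cost $R$, and set all but the first symbol of each message to zero. What remains is a scalar linear code of cost $mR$. Hence $m\ge R_{\rm sc}(T,M)/R$.

The networks so far may have many more relays than sources. We next treat a family that can have far fewer. For integers $K\ge2$ and $0<i<d$, the \emph{grid network} $\N(K,d,i)$ has source set $[K]^d$. It has one relay for each $i$-element set $J\subseteq[d]$ and each $v\in[K]^J$. This relay reads the sources $u$ with $u_J=v$.

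\begin{theorem}\label{Th:grid}
Let $\N=\N(K,d,i)$ and $s=K^d$, and let $T\in\F_q^{l\times s}$ be a target matrix.
\begin{enumerate}
\item There is a linear block code of rate at least $2^{-i}\,l^{\,i/d-1}$.
\item If every $l$ columns of $T$ are independent, this rate is at least $4^{-d}\,\mincut(\N,T)$.
\item If $T$ is typical and $q\ge s\ge6$, every scalar linear code has rate less than $28\cdot2^d/\min\{l,K^{d-i}\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Use Example~\ref{Ex:MN} with $\tau=\lceil Kl^{-1/d}\rceil$. Since $l\le K^d$, we have $Z/m\le2l^{-1/d}$ and $S/m\le l^{1/d}$. Apply Lemma~\ref{Lem:recursion} with $\mu=l$, $\beta=1$ and $f_{a,u}(\xi)=T_u^{t}\xi$, where $T_u$ is the column of $T$ indexed by $u$. Each string has length at most $m^d2^il^{1-i/d}$.

Let $A_{J,v}$ and $B_{u,J}$ be the encoding and decoding matrices. For each $u$ they satisfy
\[
\sum_J B_{u,J}A_{J,u_J}=I\otimes T_u^t ,
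\]
where $I$ has order $m^d$. Let the relay $(J,v)$ send $z_{J,v}=\sum_{u:u_J=v}B_{u,J}^tx_u$, which has the same length as $W_{J,v}$. Transposing the identity above gives
\[
\sum_{J,v}A_{J,v}^tz_{J,v}=\sum_u(I\otimes T_u)x_u .
\]
This is the required output, and the first claim follows.

For the second claim, let $b=\lfloor l^{1/d}\rfloor\ge l^{1/d}/2$ and $U=[b]^d$. The matrix $T_U$ has rank $b^d$, and $\binom dib^i$ relays read $U$. Thus
\[
\mincut(\N,T)\le\binom di2^{d-i}\,l^{\,i/d-1}\le4^d\cdot2^{-i}\,l^{\,i/d-1}.
\]

For the third claim, suppose that each relay sends at most $c$ field elements, so that the rate is $1/c$. The factorization has at most $2^dK^ic\,(l+K^{d-i})$ nonzero entries. This number exceeds $lK^d/14$, so $c>\min\{l,K^{d-i}\}/(28\cdot2^d)$.
\end{proof}

When $i=d-1$ and $K\ge l$, a relay thus sends $O_d(l^{1/d})$ symbols for each evaluation, where a scalar linear code needs $\Omega_d(l)$ for typical $T$.

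The codes above evaluate the function many times at once. We now turn to a single evaluation over a prime field. Such a field has no proper subfield, so every additive gate is linear. Nonlinear gates, however, can break one evaluation into many small ones. The precise statement is Lemma~\ref{Lem:CRT} in the Appendix.

\begin{theorem}\label{Th:circuit}
For every $0<\epsilon<1/3$ there is a $\delta>0$ such that the following holds for all $n\ge6$ and all primes $q\ge n$. Every $T\in\F_q^{n\times n}$ has a depth-two circuit with
\begin{equation}\label{Eq:wires}
O_\epsilon\!\left(\frac{n^2}{\min\{n^{1/3-\epsilon},(\log q)^\delta\}}\right)
\end{equation}
wires. If $T$ is typical, every linear depth-two circuit for $T$ has more than $n^2/14$ wires.
\end{theorem}

\begin{proof}
The last claim is the definition of a typical matrix.

Let $w=\log q$ and $g=g(\epsilon,2)$, and put $\delta=(1-\epsilon)/(2g)$. Let $P$ be the largest power of two such that $P\le n^{1/3}$ and $P^g\le\sqrt w$. Then $P^{1-\epsilon}$ is at least half the denominator in \eqref{Eq:wires}. It therefore suffices to use $O(n^2/P^{1-\epsilon})$ wires. We may assume $P^{1-\epsilon}\ge20$, since otherwise the trivial circuit will do.

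Take the array of Lemma~\ref{Lem:array} with $K=P^2$ columns and $m=P^g$ rows. By Lemma~\ref{Lem:CRT}, the evaluation of $T$ splits into $m$ instances. Each input contributes $\beta$ bits to the data of each instance, each output wants $\beta$ bits from each instance, and $m\beta\le5w$. A gate can hold $\lfloor w\rfloor\ge w/2$ bits.

Divide the outputs into at most $2n/P^2$ batches of size $K$, padding the last with zero rows. Within each batch, identify the outputs with the columns of the array, and apply Lemma~\ref{Lem:step} over $\F_2$. There are two kinds of middle gates.

\emph{Gates for a batch.} The string $(w_\lambda)_\lambda$ of a batch has $S\beta\le5wP$ bits, so it fits in $10P$ gates. Each of these reads all the inputs and is read by the outputs of that batch. Over all batches, this takes at most $20n^2/P+10nP$ wires.

\emph{Gates for a column.} For each column, store the data of all instances starred in that column. One input contributes at most $Z\beta\le5wP^{\epsilon-1}$ bits. A gate can therefore hold the contributions of $\lfloor P^{1-\epsilon}/10\rfloor\ge P^{1-\epsilon}/20$ inputs. So the column needs at most $20n/P^{1-\epsilon}+1$ gates, and they read disjoint sets of inputs. These gates are shared by all batches, and each output reads the gates of its own column. Over all columns, this takes at most $nP^2+20n^2/P^{1-\epsilon}+n$ wires.

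An output gate computes its correction from the gates of its column. Together with the gates of its batch, this gives its answers in all $m$ instances, and these determine its value. Since $P\le n^{1/3}$, we have $nP^2\le n^2/P$, and the total is $O(n^2/P^{1-\epsilon})$.
\end{proof}

In particular, $O(n^{5/3+\epsilon})$ wires suffice once $\log q\ge n^{1/(3\delta)}$. When $q$ is polynomial in $n$, which is the usual word size, the saving is a fixed power of $\log n$.

\begin{remark}
Linearity of $T$ was used only to split one evaluation into many. The same circuit evaluates $m$ copies of an \emph{arbitrary} map $\{0,1\}^n\to\{0,1\}^n$, for a suitable polynomial $m$, using $O(n^{5/3+\epsilon})$ wires of $m$ bits each. Hence a depth-two lower bound with exponent above $5/3$ cannot come from an argument that applies equally to $m$ copies and $m$-bit wires. The restriction to depth two matters here: at greater depth, one can simply route each instance to a gate of its own.
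\end{remark}

Our last result concerns data structures. Linear ones cannot do much better than storing all the answers or reading all the data. Nonlinear ones can interpolate between these extremes.

\begin{theorem}\label{Th:ds}
Fix $\gamma\ge1$, a rational $\alpha\in(0,1)$ and $0<\epsilon<1$. There is a constant $C$ such that the following holds whenever $6\le n\le k\le n^\gamma$ and $q$ is a prime with $\log q\ge n^C$. Every $T\in\F_q^{k\times n}$ has a data structure with
\[
N=O\bigl(k^\alpha n^{1-\alpha+\epsilon}\bigr)\qquad\text{and}\qquad t=O\bigl(n^{1-\alpha+\epsilon}\bigr).
\]
If $T$ is typical, every linear data structure for $T$ has $N>k/28$ or $t>n/28$.
\end{theorem}

\begin{proof}
Write $\alpha=i/d$. Let $K=\lceil k^{1/d}\rceil$, and let $P$ be the least power of two with $P\ge n^{1/d}$. Then $K\le2P^\gamma\le P^{\gamma+1}$. Take the array of Lemma~\ref{Lem:array} with $g=g(\epsilon,\gamma+1)$, and put $C=\max\{\gamma,2(d+1)g\}$.

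With $w=\log q$, we have $m^d\le(2^dn)^g\le\sqrt w$. Lemma~\ref{Lem:CRT} therefore splits the evaluation into $m^d$ instances with parameters $(n\beta,\beta)$, where $m^d\beta\le5w$. Index the outputs by distinct elements of $[K]^d$, give the remaining users zero demands, and apply Lemma~\ref{Lem:recursion} over $\F_2$. Since $n\le P^d$, each string has at most
\[
5w\max\bigl\{nP^{(\epsilon-1)i},\,P^{d-i}\bigr\}\le5wP^{d-i+\epsilon i}\le5w\cdot2^dn^{1-\alpha+\epsilon}
\]
bits, so it occupies $O(n^{1-\alpha+\epsilon})$ gates. There are $\binom diK^i=O(k^\alpha)$ strings, and each output reads $\binom di$ of them.

A linear data structure gives a factorization with at most $kt+Nn$ nonzero entries. Since $q\ge k$, this number exceeds $kn/14$ when $T$ is typical.
\end{proof}

For any polynomial number of linear queries, a small $\alpha$ thus gives space as close to linear in the exponent as desired, together with polynomially sublinear time.

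\section{Conclusion}\label{Sec:conclusion}

When the topology may be chosen under a bound on the fan-in, the cut-set bound describes the cost of every linear function to within a factor of two. The much larger cost predicted by counting parameters is a property of scalar linear codes only. Several questions remain.
\begin{itemize}
\item Do nonlinear gates save an unbounded factor for a single evaluation over $\F_2$? Our method needs symbols that can be split.
\item What is the least exponent that can replace $5/3$ in depth two? We have no matching lower bound for Theorem~\ref{Th:circuit} or for Theorem~\ref{Th:ds}. In particular, we do not know whether long words allow nearly linear space together with time $n^\epsilon$.
\item Can the cost in Theorem~\ref{Th:poly} be attained with $s^{1+\epsilon}$ relays?
\item What is the exact worst-case value of $R(T,M)$ when $lM$ and $s$ are comparable?
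\end{itemize}

\appendix

\begin{lemma}\label{Lem:CRT}
Let $q\ge n$ be prime, let $w=\log q$, and let $1\le m\le\sqrt w$ be an integer. There are an integer $\beta\le5w/m$ and maps $\pi_1,\dots,\pi_m:\F_q\to\{0,1\}^\beta$ with the following property. For every $c\in\F_q^n$ there are functions $f_1,\dots,f_m$, with values in $\{0,1\}^\beta$, such that $\sum_jc_jx_j$ is determined by the $m$ values
\[
f_a\bigl(\pi_a(x_1),\dots,\pi_a(x_n)\bigr),\qquad a\in[m].
\]
\end{lemma}

\begin{proof}
Let $b=\lceil3w/m\rceil$ and $\beta=b+m$. Then $m\beta\le3w+m+m^2\le5w$. By Bertrand's postulate, there is a prime $p_a$ between $2^{b+a-1}$ and $2^{b+a}$ for each $a\in[m]$. These primes are distinct and smaller than $2^\beta$, and their product exceeds $2^{bm}\ge q^3$.

Represent field elements by integers in $[0,q)$, and let $\pi_a$ be reduction modulo $p_a$. The integer $Y=\sum_jc_jx_j$ satisfies $0\le Y<nq^2\le q^3$. Its residue modulo $p_a$ is a function $f_a$ of $\pi_a(x_1),\dots,\pi_a(x_n)$. By the Chinese remainder theorem, the $m$ residues determine $Y$, and hence $Y$ modulo $q$.
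\end{proof}

\begin{thebibliography}{99}

\bibitem{AF}
R. Appuswamy and M. Franceschetti, ``Computing linear functions by linear coding over networks,'' \emph{IEEE Trans. Inf. Theory}, vol. 60, 2014; arXiv:1102.4825.

\bibitem{GYYL}
X. Guang, R. W. Yeung, S. Yang, and C. Li, ``Improved upper bound on the network function computing capacity,'' \emph{IEEE Trans. Inf. Theory}, vol. 65, 2019.

\bibitem{GSZ}
X. Guang, X. Sun, and R. Zhang, ``Distributed source coding for compressing vector-linear functions,'' arXiv:2508.02996, 2025.

\bibitem{XG}
M. Xu and G. Ge, ``Linear network codes for vector-linear network function computation over three-layer networks,'' arXiv:2608.01566, 2026.

\bibitem{DFZ}
R. Dougherty, C. Freiling, and K. Zeger, ``Insufficiency of linear coding in network information flow,'' \emph{IEEE Trans. Inf. Theory}, vol. 51, 2005.

\bibitem{LS}
E. Lubetzky and U. Stav, ``Nonlinear index coding outperforming the linear optimum,'' \emph{IEEE Trans. Inf. Theory}, vol. 55, 2009.

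\bibitem{WSJC}
K. Wan, H. Sun, M. Ji, and G. Caire, ``Distributed linearly separable computation,'' \emph{IEEE Trans. Inf. Theory}, vol. 68, 2022.

\bibitem{NPME}
K. K. K. Namboodiri, E. Peter, D. Malak, and P. Elia, ``Fundamental limits of distributed computing for linearly separable functions,'' preprint, 2025.

\bibitem{KE}
A. Khalesi and P. Elia, ``Tessellated distributed computing,'' \emph{IEEE Trans. Inf. Theory}, vol. 71, 2025.

\bibitem{JS1}
S. Jukna and G. Schnitger, ``Min-rank conjecture for log-depth circuits,'' \emph{J. Comput. Syst. Sci.}, vol. 77, 2011.

\bibitem{DGW}
Z. Dvir, A. Golovnev, and O. Weinstein, ``Static data structure lower bounds imply rigidity,'' in \emph{Proc. ACM Symp. Theory of Computing}, 2019.

\bibitem{JS2}
S. Jukna and G. Schnitger, ``Circuits with arbitrary gates for random operators,'' preprint, 2010.

\bibitem{MN}
M. A. Maddah-Ali and U. Niesen, ``Fundamental limits of caching,'' \emph{IEEE Trans. Inf. Theory}, vol. 60, 2014.

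\bibitem{YCTC}
Q. Yan, M. Cheng, X. Tang, and Q. Chen, ``On the placement delivery array design for centralized coded caching scheme,'' \emph{IEEE Trans. Inf. Theory}, vol. 63, 2017.

\bibitem{WSJTC}
K. Wan, H. Sun, M. Ji, D. Tuninetti, and G. Caire, ``On the optimal load-memory tradeoff of cache-aided scalar linear function retrieval,'' \emph{IEEE Trans. Inf. Theory}, vol. 67, 2021.

\bibitem{STD}
K. Shanmugam, A. M. Tulino, and A. G. Dimakis, ``Coded caching with linear subpacketization is possible using Ruzsa--Szemer\'edi graphs,'' in \emph{Proc. IEEE Int. Symp. Inf. Theory}, 2017.

\bibitem{AMS}
N. Alon, A. Moitra, and B. Sudakov, ``Nearly complete graphs decomposable into large induced matchings and their applications,'' in \emph{Proc. ACM Symp. Theory of Computing}, 2012.

\bibitem{NW}
N. Nisan and A. Wigderson, ``Hardness vs randomness,'' \emph{J. Comput. Syst. Sci.}, vol. 49, 1994.

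\bibitem{KU}
K. S. Kedlaya and C. Umans, ``Fast polynomial factorization and modular composition,'' \emph{SIAM J. Comput.}, vol. 40, 2011.

\bibitem{AA}
B. Applebaum and B. Arkis, ``On the power of amortization in secret sharing: $d$-uniform secret sharing and CDS with constant information rate,'' in \emph{Proc. Theory of Cryptography Conf.}, 2018.

\bibitem{YJ}
Y. Yao and S. A. Jafar, ``On the generic capacity of $K$-user symmetric linear computation broadcast,'' \emph{IEEE Trans. Inf. Theory}, vol. 70, 2024.

\bibitem{RBG}
L. R\'onyai, L. Babai, and M. K. Ganapathy, ``On the number of zero-patterns of a sequence of polynomials,'' \emph{J. Amer. Math. Soc.}, vol. 14, 2001.

\end{thebibliography}
\end{document}
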